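\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{\it Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\lct}{\mathrm{lct}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\dv}{\mathrm{div}}
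\newcommand{\tr}{\mathrm{tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\hvol}{\widehat{\rm vol}}
\numberwithin{equation}{section}

\title{Dimension-free boundedness of klt singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $n$-dimensional klt singularity of local volume at least $\theta n^n$ is a finite quotient of a singularity whose multiplicity and embedding codimension are bounded in terms of $\theta$ alone. The proof uses the holonomy of Brownian loops to show that a K-semistable cone of high dimension has either a finite cover or a hyperplane section of almost the same volume density. As applications, isolated klt singularities of large volume and high dimension are finite quotients of complete intersections, and Sasaki--Einstein manifolds of large volume and high dimension are covered by links of weighted complete intersections.
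\end{abstract}

\maketitle

\section{Introduction}

All varieties in this paper are complex. The normalized volume function of \cite{Li18} attaches to an $n$-dimensional klt singularity $x\in X$ its local volume $\hvol(x,X)$. We call
\[
\theta(x,X):=\hvol(x,X)/n^n\in(0,1]
\]
the \emph{density} of the singularity.

Two theorems of Xu and Zhuang show how strongly this number controls $X$. From the uniqueness of the minimizing valuation, they deduced that the local fundamental group of the smooth locus has order at most $1/\theta(x,X)$ \cite{XZ21}. After completing the Stable Degeneration Conjecture \cite{XZ25}, they bounded the multiplicity and the embedding dimension in terms of $n$ and a lower bound on the density \cite{XZ24}. The first bound does not involve the dimension. The second one has to, since $\bC^n/\{\pm1\}$ has density $1/2$ and multiplicity $2^{n-1}$.

\subsection{Main Theorems}

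We show that the fundamental group is the only reason for this dependence on $n$. Denote by $\tilde x\in\tX$ the \emph{universal cover} of the germ $x\in X$, that is, the normal finite cover induced by the universal cover of its smooth locus. Thus $X=\tX/G$ with $|G|\le 1/\theta(x,X)$.

\begin{thm}\label{t-main}
For every $\theta>0$ there is a constant $C(\theta)$ with the following property. If $x\in X$ is a klt singularity of any dimension $n$ with $\hvol(x,X)\ge\theta n^n$, then
\[
\mult_{\tilde x}\tX\le C(\theta)\qquad\text{and}\qquad \dim\fm_{\tilde x}/\fm_{\tilde x}^2\le n+C(\theta).
\]
\end{thm}

When the singular locus is small, this determines the form of the equations.

\begin{thm}\label{t-ci}
For every $\theta>0$ there is a constant $N(\theta)$ with the following property. Let $x\in X$ be a klt singularity with $\hvol(x,X)\ge\theta n^n$ whose singular locus has codimension greater than $N(\theta)$. Then $\tX$ is a complete intersection of at most $C(\theta)$ hypersurfaces.

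In particular, an isolated klt singularity of density at least $\theta$ and dimension greater than $N(\theta)$ is a finite quotient of a complete intersection.
\end{thm}

For Ricci-flat cones the statement becomes a structure theorem under an arbitrarily weak volume pinching condition. No regularity of the Reeb field is assumed.

\begin{cor}\label{c-sasaki}
Let $\Sigma$ be a compact Sasaki--Einstein manifold of dimension $2n-1$ with ${\rm Vol}(\Sigma)\ge\theta\,{\rm Vol}(S^{2n-1})$. If $n>N(\theta)$, then the universal cover of $\Sigma$ is the link of a weighted homogeneous complete intersection of codimension at most $C(\theta)$. In particular, $\pi_i(\Sigma)=0$ for $2\le i\le n-2$.
\end{cor}

\begin{rem}
The cone over the Fermat hypersurface of degree $d$ has density tending to $de^{1-d}$ as $n\to\infty$, so hypersurfaces of every degree occur. The assumption on the singular locus in Theorem \ref{t-ci} is needed, as one sees by multiplying a fixed singularity by $\bC^m$. Our constants are not effective.

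The previously known dimension-free descriptions of klt singularities concern the largest densities, such as the characterization of smooth points in \cite{LiuX19}. Theorem \ref{t-ci} is also related to the results around Hartshorne's conjecture, which produce complete intersections from a bound on the degree or on the number of equations (see \cite{Fal81, ESS21}). Here no such bound is assumed, and obtaining one is the main difficulty.
\end{rem}

\subsection{Outline of the proof}

By stable degeneration, we may work with a K-semistable cone. After a small perturbation it carries a singular Ricci-flat K\"ahler cone metric. The main step is the following dichotomy (Theorem \ref{t-dichotomy}): if the dimension $n$ is large compared to $1/\theta$, then the cone has either a nontrivial cover that is \'etale in codimension two, or many functions of degree at most $1+n^{-4/5}$.

To prove it, we study in Section \ref{s-holonomy} parallel transport along the Ornstein--Uhlenbeck process on the cone. The density bounds the entropy of the heat kernel, as in \cite{Ni04}. We deduce that the holonomy of a long random loop is close to the identity with probability at least about $\theta$. The guiding principle, that a small deficit in the logarithmic Sobolev inequality forces a mixture of few Gaussians, is familiar in Euclidean space (see \cite{ELS20}). The outcome is a finitely valued frame of the tangent bundle that is almost parallel.

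In Section \ref{s-dichotomy} we turn this frame into algebraic data. A single-valued frame gives the almost linear functions. A $k$-valued frame gives polynomials that almost satisfy the equations of the $k$-th symmetric product of a vector space. By projecting alternately onto this variety and onto holomorphic maps, we make them satisfy the equations exactly. This is an analytic counterpart of the rigidity of quotient singularities \cite{Sch71}, and it produces the cover.

In Section \ref{s-section} we show that almost linear functions allow us to lower the dimension by one while losing a factor of at most $1-n^{-4/3}$ in density. A cover at least doubles the density, and the product of the losses converges. We therefore reach a bounded dimension, where \cite{XZ24} applies, and the covers can be lifted back to the original singularity.

\section{Preliminaries}

\noindent{\bf Notation and Conventions:} All boundaries $\Delta$ on singularities are effective $\bQ$-linear combinations of principal divisors. In particular, the underlying variety of a klt pair is klt. A \emph{cone} is an affine klt pair $(X,\Delta)$ with a good torus action and a Reeb vector $\xi$, which we identify with its valuation. Unless stated otherwise, $n=\dim X$, we normalize $A_{X,\Delta}(\xi)=n$, and degrees are taken with respect to $\xi$. The cone is \emph{K-semistable} if $\xi$ minimizes the normalized volume. We often omit the base point. The letters $C,c$ denote positive constants that do not depend on $n$.

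\subsection{Local volumes}

We use the following results.

\begin{thm}\label{t-known}
Let $x\in(X=\Spec\,R,\Delta=\sum c_i\dv(g_i))$ be a klt singularity.
\begin{enumerate}
\item {\rm(\cite{LiuX19, XZ21, Bra21})} We have $\theta(X)\le1$. A finite quasi-\'etale morphism of germs $Y\to X$ of degree $d$ satisfies $\theta(Y)=d\,\theta(X)$. The local fundamental group of the smooth locus is finite.
\item {\rm(\cite{XZ25, LX18})} Let $v$ minimize $\hvol_{X,\Delta}$. Then $\gr_vR$ is finitely generated, and it is also the graded ring of a divisorial valuation. Its spectrum $X_0$, with the boundary $\Delta_0=\sum c_i\dv({\rm in}_vg_i)$ and the induced Reeb vector $\xi_v$, is a K-semistable cone. Moreover $A_{X_0,\Delta_0}(\xi_v)=A_{X,\Delta}(v)$ and $\vol(\xi_v)=\vol(v)$.
\item {\rm(\cite{XZ21})} On a K-semistable cone, $A_{X,\Delta}(u)\ge S(\xi;u)$ for every valuation $u$ centered at the vertex. Here $S(\xi;u)$ is the limit of $n\sum u(f_i)/\sum\xi(f_i)$, where $\{f_i\}$ is a basis of $R/\fa_m(\xi)$ compatible with $\xi$ and $u$, and $m\to\infty$.
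\item {\rm(\cite[Theorem 1.3]{XZ24})} If $\theta(X)\ge\theta$, then $\mult_xX$ is bounded in terms of $n$ and $\theta$.
\end{enumerate}
\end{thm}

\subsection{Lifting covers}

\begin{defn}
A singularity has \emph{property $P(e)$} if its completed local ring has a finite extension which is \'etale outside a subset of codimension at least three, and which is a normal Cohen--Macaulay local domain of multiplicity at most $e$.
\end{defn}

\begin{lem}\label{l-lift}Let $(R,\fm)$ be the local ring of a singularity, with an $\bN$-filtration by $\fm$-primary ideals that defines the $\fm$-adic topology. Assume that $\gr R$ is a finitely generated normal domain. If the vertex of $\Spec(\gr R)$ has property $P(e)$, then so does $R$.
\end{lem}

\begin{proof}
We first check that the given extension is graded. The Euler derivation of $\gr R$ lifts to the extension and to its Galois closure, since they are normal and \'etale in codimension one. Let $s$ be a generalized eigenvector with eigenvalue $\lambda$. Its conjugates are too, so the coefficients of its minimal polynomial are homogeneous of degrees $\lambda,2\lambda,\dots$. Hence $\lambda$ is rational with bounded denominator, and differentiating the equation shows that $s$ is an eigenvector. After rescaling the indices, the extension is therefore the completion of a finite graded $\gr R$-algebra $B$.

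Let $\mathcal R=\bigoplus_{i\in\mathbb Z}\fa_it^{-i}$ be the extended Rees algebra. Let $U\subset\Spec(\gr R)$ be the locus over which $B$ is \'etale. The cover of $U$ lifts uniquely, hence equivariantly, to the thickening of $U$ in $\Spec(\mathcal R/t^j)$. Let $B_j$ be its ring of functions. We have $H^1(U,B)=0$, since $B$ has depth at least three along the complement of $U$. So the sequences $0\to B\to B_{j+1}\to B_j\to0$ are exact.

The limit $S$ of the degree zero parts of the $B_j$ is a complete filtered $\widehat R$-algebra with $\gr S=B$. Thus $S$ is finite, normal and Cohen--Macaulay. The module $\Omega_{S/\widehat R}$ has a filtration whose graded module is a quotient of $\Omega_{B/\gr R}$, so its support has codimension at least three. Finally, $\gr(\fm_S^j)\supseteq\fm_B^j$ gives $\mult(S)\le\mult(B)$.
\end{proof}

\subsection{Ricci-flat cones}

When $\xi$ is rational, the quotient of the punctured cone is a log Fano pair $(S,\Delta_S)$, called the \emph{base}. We say that the cone is \emph{Ricci-flat} if the base is given a K\"ahler--Einstein metric. Writing its potential as $n\log r^2$, we get a cone metric $\omega=\frac i2\partial\bar\partial r^2$ with locally bounded potential. Such a cone is K-semistable, and
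\[
\mu=\frac{e^{-r^2/2}\,dV}{(2\pi)^n\,\theta(X,\Delta)}
\]
is a probability measure (see \cite{LL19, LX18}).

We fix a homogeneous function $h$ such that $M=\{h\ne0\}$ is smooth and disjoint from $\Delta$, and $\omega$ is smooth and Ricci-flat on $M$. Two regularity results will be used.
\begin{enumerate}
\item[(R1)] On bounded sets, $|\nabla h|$ is bounded by a negative power of $|h|$. This follows from the Laplacian estimate in \cite[Appendix B]{BBEGZ} and the Monge--Amp\`ere equation.
\item[(R2)] Near a general point of a component $\{z_1=0\}$ of $\{h=0\}$, the metric is quasi-isometric to $|z_1|^{-2a}|dz_1|^2+\sum_{j>1}|dz_j|^2$ for some $a\in[0,1)$, by \cite[Section 6]{GP16}.
\end{enumerate}

\begin{lem}\label{l-model}
Let $(X,\Delta;\xi)$ be a K-semistable cone and let $\eta>0$ be small and rational. There are a rational Reeb vector $\xi'$ arbitrarily close to $\xi$ and a boundary $D$, with $(X,\Delta+D)$ lc, such that $(X,\Delta+\eta D;\xi')$ is Ricci-flat after renormalizing $\xi'$.
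\end{lem}

We call this cone an \emph{$\eta$-model}. Its density is at least $(1-\eta)^n\theta(X,\Delta)$.

\begin{proof}
The valuation ideals of $\xi'$ are squeezed between those of $(1\pm o(1))\xi$ as $\xi'\to\xi$. So $S(\xi';u)\le(1+o(1))S(\xi;u)$ uniformly in $u$. Apply Theorem \ref{t-known}(3) to $u=a\xi'+\ord_E$, where $E$ is a divisor over the base, and let $a\to0$. We find that the stability threshold of the base exceeds $1-\eta$ when $\xi'$ is close to $\xi$. By \cite[Section 7]{BL22}, the base becomes uniformly K-stable after adding $\eta$ times a general anticanonical $\bQ$-divisor. It is then K\"ahler--Einstein by \cite{LTW22}.
\end{proof}

\subsection{The Ornstein--Uhlenbeck process}

Let $\br=r\partial_r$ and $L=\Delta_\omega-\br$. We denote by $P_t$ the Friedrichs semigroup of $L$ on $L^2(M,\mu)$, and by $p_t$ its kernel with respect to $\mu$. The corresponding semigroup of the connection Laplacian on tensors is denoted by $\vec P_t$.

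The next statement is a form of the RCD property, which was recently established for compact klt spaces in \cite{GSS26} (see also \cite{FS26} for pairs). We give a direct proof in our setting.

\begin{prop}\label{p-commute}
Compactly supported sections are dense in $W^{1,2}(M,\mu)$, and
\[
\nabla P_tf=e^{-t}\vec P_t\nabla f\qquad\text{for all }f\in W^{1,2}(M,\mu).
\]
\end{prop}

\begin{proof}
In this proof, constants may depend on the cone. Let $\psi=\log|h|^2$. Let $\chi_j=\chi(\psi/j)$, where $\chi=0$ on $(-\infty,-2]$ and $\chi=1$ on $[-1,\infty)$. Then
\[
(|\nabla\chi_j|^2+|\Delta_\omega\chi_j|)\,dV\le \frac Cj\,m_j,\qquad m_j:=\frac1j|\nabla\psi|^2\,1_{\{-2j<\psi<-j\}}\,dV.
\]
Up to a constant, $m_j$ is the average of $dd^c\max(\psi,-t)\wedge\omega^{n-1}$ over $t\in[j,2j]$. So it converges weakly to a multiple of $[\dv\,h]\wedge\omega^{n-1}$. This limit does not charge analytic sets of codimension two, as the potential is locally bounded. In particular $\nabla\chi_j\to0$ in $L^2$ on bounded sets, and the density statement follows by truncation.

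Let $u\in W^{1,2}$ be smooth on $M$, with bounded support and $\Delta_\omega u\in L^2$. We claim that $\nabla^2u\in L^2$.

Choose a complete K\"ahler metric $\omega'$ on the affine manifold $M$. For the complete metric $\omega_\epsilon=\omega+\epsilon\omega'$, the $L^2$ norms of $\partial\bar\partial f$ and $\Delta_{\omega_\epsilon}f$ agree up to a universal factor. So for $g\in C_c^\infty(M)$, the functions $u_\epsilon=(1-\Delta_{\omega_\epsilon})^{-1}g$ and the forms $du_\epsilon$, $\partial\bar\partial u_\epsilon$ have norm at most $C\|g\|_2$. Their weak limit is $(1-\Delta_\omega)^{-1}g$, by the density statement. Approximating $(1-\Delta_\omega)u$ by such $g$, we see that $\alpha=\partial u$ satisfies $\bar\partial\alpha\in L^2$.

Now put $D=1+\epsilon|\alpha|^2$ and $b=\epsilon\langle\bar\partial\alpha,\alpha\rangle/D$. Since $\omega$ is Ricci-flat, $\sum_i[\nabla_i,\nabla_{\bar i}]\alpha=0$. A direct computation in a unitary frame gives
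\begin{equation}\label{e-bochner}
{\rm Re}\sum_i\nabla_i\big(\nabla_{\bar i}\log D-2b_{\bar i}\big)\ \ge\ \frac{\epsilon}{D^2}\sum_i|\nabla_i\alpha|^2-\epsilon\sum_i|\nabla_{\bar i}\alpha|^2.
\end{equation}
We integrate this against $\chi_j$. The term with $b\in L^2$ tends to zero. For the other term, we need $j^{-1}\int\log D\,dm_j\to0$. On any set $U$, Jensen's inequality gives
\[
\frac1j\int_U\log D\,dm_j\le\frac{m_j(U)}j\log\Big(1+\frac{\epsilon}{m_j(U)}\int_U|\alpha|^2dm_j\Big).
\]
By (R1), $\int|\alpha|^2dm_j\le e^{Cj}$. Hence a small neighborhood of a set of codimension two contributes arbitrarily little.

It remains to treat a chart as in (R2). There $\alpha_1$, $|z_1|^a\partial_{\bar1}\alpha_1$, and $\alpha_i$, $\partial_{\bar1}\alpha_i$ for $i>1$, are in the Euclidean $L^2$. For $0<s<1$, the Cauchy transform in $z_1$ maps $L^2(|z_1|^{2s})$ to $L^2(|z_1|^{2s-2})$, by the Stein--Weiss inequality. An $L^2$ holomorphic function on the punctured disc extends to the disc. It follows that $|\alpha|_\omega^2|z_1|^{\delta-2}$ is locally integrable for every $\delta>0$. So $\int|\alpha|^2dm_j=e^{o(j)}$ in the chart, as required.

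Letting $j\to\infty$ and then $\epsilon\to0$ in \eqref{e-bochner} proves the claim. The Caccioppoli inequality with radial cutoffs now shows that $\nabla P_tf\in W^{1,2}(M,\mu)$. Both $e^t\nabla P_tf$ and $\vec P_t\nabla f$ solve the connection heat equation in this space, so they coincide.
\end{proof}

Thus $P_t1=1$, and the diffusion $x_t$ generated by $L$ never leaves $M$. We take it to be stationary with law $\mu$. Let $\tau_{s,t}\colon T_{x_t}\to T_{x_s}$ be parallel transport along the path; it is unitary. Since $\nabla\br={\rm id}$, the vector $Z_t=\tau_{0,t}\br(x_t)$ satisfies $dZ=\sqrt2\,dB-Z\,dt$ for a Brownian motion $B$ in $T_{x_0}$. Writing $q=e^{-t}$, we have
\begin{equation}\label{e-gauss}
Z_t=qZ_0+\sqrt{1-q^2}\,G,
\end{equation}
where, given the past, $G$ is a standard Gaussian vector in $T_{x_0}$.

Proposition \ref{p-commute} has the following standard consequences (see \cite{Bis84} and \cite[Chapters 4--5]{BGL14}). Bismut's formula holds:
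\begin{equation}\label{e-bismut}
\nabla_x\log p_t(x,y)=\frac q{1-q^2}\,\bE[Z_t-qZ_0\mid x_0=x,\ x_t=y].
\end{equation}
The measures $\mu$ and $P_t(x,\cdot)$ satisfy the Poincar\'e and logarithmic Sobolev inequalities, and there is a gradient bound:
\begin{equation}\label{e-lsi}
{\rm Var}(f)\le\int|\nabla f|^2,\qquad{\rm Ent}(f)\le\frac12\int\frac{|\nabla f|^2}f,\qquad|\nabla P_tf|^2\le\frac{q^2}{1-q^2}P_t|f|^2.
\end{equation}
A homogeneous regular function of degree $\lambda$ satisfies $Lf=-\lambda f$, and
\begin{equation}\label{e-eigen}
\|df\|_2^2=\lambda\|f\|_2^2,\qquad\|\nabla df\|_2^2=\lambda(\lambda-1)\|f\|_2^2.
\end{equation}
By hypercontractivity, a regular map $f$ to any Hermitian space, with components of degree at most $\lambda$, satisfies
\begin{equation}\label{e-hyper}
\|f\|_p+\|df\|_p\le C(p,\lambda)\|f\|_2.
\end{equation}
Here and below, unmarked norms of tensors are Hilbert--Schmidt norms.

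Let $\Pi$ be the orthogonal projection onto $L^2$ holomorphic functions on $M$. Such functions extend to $X$ by (R2) and normality, so $\Pi$ commutes with $L$. H\"ormander's estimate on the Stein manifold $M$ gives
\begin{equation}\label{e-hormander}
\|f-\Pi f\|_2\le C\|\bar\partial f\|_2.
\end{equation}
None of these constants depends on the cone.

\subsection{Sequences of cones}

Most of our arguments concern a sequence of Ricci-flat cones with $n\to\infty$. We suppress the index and pass to subsequences freely. We write $f\approx g$ if their distance tends to zero in probability. For example, $r^2/2n\approx1$. A limit that holds for each fixed value of a parameter still holds if the parameter tends to infinity \emph{slowly} enough.

\begin{lem}\label{l-gaussian}
Fix $m$. Let $f_1,\dots,f_m$ be orthonormal homogeneous functions whose degrees tend to $1$. Then $\langle df_i,df_j\rangle\to\delta_{ij}$ in $L^1$, and $(f_1,\dots,f_m)$ converges in law to a standard complex Gaussian vector. Hence, if $m\to\infty$ slowly, then $f=m^{-1/2}(f_1,\dots,f_m)$ satisfies $|f|\approx1$ and $\|df\|_\op\approx0$.
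\end{lem}

\begin{proof}
By \eqref{e-eigen}, $\tau_{0,1}df_i(x_1)-df_i(x_0)\to0$ in $L^2$. So $\langle df_i,df_j\rangle$ is almost fixed by $P_1$. It is bounded in $L^4$ by \eqref{e-hyper}, so the Poincar\'e inequality shows that it is close to its mean. For $\phi\in C_c^\infty(\bC^m)$ we have $\int L(\phi(f_1,\dots,f_m))\,d\mu=0$. Therefore every limit law is invariant under the Euclidean Ornstein--Uhlenbeck operator.
\end{proof}

\begin{lem}\label{l-negative}
\begin{enumerate}
\item Let $f$ be homogeneous of degree $w\to1$, with $\|f\|_2=1$. Then $\log\big(|f|^2/(r^2/2n)^w\big)$ has uniformly exponential tails.
\item Let $f$ be a regular map to a Hermitian space, with $\|f\|_2\le C$. Assume that its components are homogeneous, with degrees tending uniformly to some $\lambda>0$. If $|f|\approx1$ and $\|df\|_\op\approx0$, then $\limsup\int|f|^{-p}d\mu<\infty$ for every $p$.
\end{enumerate}
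\end{lem}

In case (2), the log canonical threshold of the ideal of $f$ tends to infinity. Hence so does the codimension of $\{f=0\}$.

\begin{proof}
Let $\omega_S=i\partial\bar\partial\log r^2$, and let $\nu$ be the image of $\mu$ on the base. Let $u$ be $\omega_S$-psh, let $0<b<n$ and $t>1$, and put $u_t=b\max(u,-t)$. The K\"ahler--Einstein metric $n\omega_S$ minimizes the Ding functional \cite{BBEGZ}. With $E$ the Monge--Amp\`ere energy and $\MA$ of total mass one, this gives
\[
\log\int e^{-u_t}d\nu\le-E(u_t)\le-\int u_t\,\MA(u_t).
\]
If $\MA(bu)$ gives mass at least $\gamma$ to $\{u\ge-1\}$, we conclude that
\begin{equation}\label{e-tail}
\nu(u<-t)\le e^{b-\gamma bt}.
\end{equation}

For (1), apply this with $b=1$ to the given function divided by $w$. We have $\MA(u)\ge(1-1/n)^{n-1}\nu$, so $\gamma\ge c$ by Lemma \ref{l-gaussian}. The upper tail is controlled by $\|f\|_2$.

For (2), let $\lambda_j$ be the degrees, and define $s$ by $\sum|f_j|^2e^{-\lambda_js}=1$. This is the pullback of the logarithm of the squared Minkowski functional of a ball, so it is psh. The function $u=s-\log(r^2/2n)$ descends to the base, and $u\approx0$. Let $H\ge0$ be the matrix of $i\partial\bar\partial s$ with respect to $n\omega_S$.

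Differentiate the equation defining $s$. Where $|f|$ is close to $1$, we find that $s_{i\bar j}$ equals $(1+o(1))\lambda^{-1}\langle\partial_if,\partial_jf\rangle$, up to a matrix of rank at most three and norm $O(\|df\|_\op^2)$. By \eqref{e-eigen} and \eqref{e-hyper}, there is therefore a set of measure $1-o(1)$ on which $u\ge-1$ and $\|H\|_\op=o(1)$, and on which $\tr H$ has mean $1+o(1)$. On this set
\[
\frac{\MA(bu)}{\nu}=\det\Big(1-\frac bn+bH\Big)\ge\exp\big((1-o(1))\,b\,\tr H-b-o(1)\big).
\]
Jensen's inequality gives $\gamma\to1$ for every fixed $b$. Now (2) follows from \eqref{e-tail}, since each negative moment of $r^2/2n$ is bounded for large $n$.
\end{proof}

\section{Holonomy of Brownian loops}\label{s-holonomy}

In this section we fix a sequence of Ricci-flat cones with $n\to\infty$ and density at least $\theta$. Constants may depend on $\theta$. For a linear map on a tangent space we use the normalized norm $\|A\|_*^2=\frac1{2n}\tr_\bR(A^*A)$. Our aim is to construct an almost parallel, finitely valued frame.

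\subsection{Entropy}

Let $\bar\tau_t(x_0,x_t)=\bE[\tau_{0,t}\mid x_0,x_t]$, which is a contraction. Set
\[
I(t)=\bE\log p_t(x_0,x_t),\qquad a(t)=\bE\big|Z_t-\bE[Z_t\mid x_0,x_t]\big|^2.
\]

We will use the following observation twice. Let $\Gamma$ be an equivariant map from frames to unit vectors of a unitary representation, and let $\bar\Gamma_t=\bE[\Gamma(\tau_{0,t})\mid x_0,x_t]$. As a function of the endpoint, $p_t\bar\Gamma_t$ solves the connection heat equation. Hence
\[
(\partial_t-L)\big(p_t(1-|\bar\Gamma_t|^2)\big)=2p_t|\nabla\bar\Gamma_t|^2.
\]
A nonnegative solution dominates the one given by Duhamel's formula. So
\begin{equation}\label{e-dissipation}
2\int_s^t\bE|\nabla\bar\Gamma_{t'}|^2dt'\le\bE|\bar\Gamma_s|^2-\bE|\bar\Gamma_t|^2.
\end{equation}

\begin{lem}\label{l-entropy}
\begin{enumerate}
\item $\log\theta-n\log(1-q^2)\le I(t)\le-\frac12I'(t)\le\frac{nq^2}{1-q^2}$.
\item $\int_0^\infty e^{-2t}a(t)\,dt\le\log(1/\theta)$.
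\item $\bE\|\tau_{0,t}-\bar\tau_t\|_*^2\le Ce^{2t}/n$. Every interval of length one contains a time $t$ with $\bE\|\nabla\bar\tau_t\|_*^2\le Ce^{2t}/n$, the derivative being taken in either variable.
\end{enumerate}
\end{lem}

We call the times in (3) \emph{good}.

\begin{proof}
By \eqref{e-gauss} and \eqref{e-bismut},
\begin{equation}\label{e-fisher}
-I'(t)=\bE|\nabla\log p_t|^2=\frac{2nq^2}{1-q^2}-\frac{q^2a(t)}{(1-q^2)^2}.
\end{equation}
Together with \eqref{e-lsi}, this gives the last two inequalities in (1).

For the first one, fix $x_0\in M$. Let $\rho_t$ be the density of $x_t$ with respect to $dV$, and let $H(t)=-\int\rho_t\log\rho_t$. By \eqref{e-bismut} for the reversed path, $\nabla\log\rho_t$ is the conditional expectation of $-\tau_{0,t}^{-1}(Z_t-qZ_0)/(1-q^2)$. So
\[
H'(t)=\int|\nabla\log\rho_t|^2\rho_t-2n\le\frac{2nq^2}{1-q^2}.
\]
Thus $H(t)-n\log(2\pi e(1-q^2))$ is nonincreasing. Its limit at $t=0$ is at most zero. Indeed, outside an event of probability $O(t^2)$, the point $x_t$ lies in a normal coordinate ball. It has covariance $(2+o(1))t$ there, and Gaussians maximize entropy. The contribution of the exceptional event is at most $o(1)$, by comparison with $\mu$. Since $I=-\bE H+n\log(2\pi e)+\log\theta(X,\Delta)$, this proves (1). Integrating \eqref{e-fisher} from $t$ to $\infty$ then gives (2).

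For (3), write $Z_{t+s}=\tau_{0,t}\big(e^{-s}\br(x_t)+\sqrt{1-e^{-2s}}\,G\big)$. Conditioning on the whole path over $[t,t+s]$ can only decrease the expected conditional variance. Hence
\[
a(t+s)\ge2n(1-e^{-2s})\,\bE\|\tau_{0,t}-\bar\tau_t\|_*^2.
\]
Average over $s\in[1,2]$ and use (2). The bound on $\nabla\bar\tau_t$ follows from \eqref{e-dissipation} and time reversal.
\end{proof}

\subsection{Long loops}

Lemma \ref{l-entropy} says that parallel transport is determined by the endpoints as long as $e^{2t}\ll n$. We now go past this threshold.

For $\beta>0$ and $A\in{\rm Hom}(T_x,T_y)$, let $\gamma_A$ be the density of the Gaussian with mean $\beta A$ and unit covariance for $\|\cdot\|_*$. Set $\Gamma^\beta(A)=\sqrt{\gamma_A}$. This is a unit vector in $L^2$, and
\begin{equation}\label{e-kernel}
\langle\Gamma^\beta(A),\Gamma^\beta(A')\rangle=\exp\big(-\beta^2\|A-A'\|_*^2/8\big).
\end{equation}
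So $\bE|\bar\Gamma_t^\beta|^2$ is the mean of \eqref{e-kernel} over the transports along two independent paths with common endpoints. By \eqref{e-dissipation} it is nonincreasing in $t$.

\begin{prop}\label{p-loop}
If $e^{2t_1}\le n^{5/4}$, then $\liminf\bE|\bar\Gamma^\beta_{t_1}|^2\ge\theta$ for every fixed $\beta$.
\end{prop}

\begin{proof}
Choose good times $t,T$ with $e^{2t}\in[n^{3/4},e^2n^{3/4}]$ and $e^{2T}\in[n^{1/2},e^2n^{1/2}]$. We may assume $t_1=t+T$. Write $y=x_0$, $x=x_t$, $z=x_{t+T}$, and put
\[
A=\bar\tau_t(y,x)\,\bar\tau_T(x,z).
\]
By Lemma \ref{l-entropy}(3), $A\approx\tau_{0,t+T}$ and $\bE\|\nabla_xA\|_*^2\to0$.

Fix $y$ and $z$. The conditional law of $x$ is proportional to $u\pi$, where $u=p_t(y,\cdot)$ and $\pi=P_T(z,\cdot)$. Given $x$, sample $\zeta$ with density $\gamma_{A(x)}$. Let $J(y,z)$ be the mutual information of $x$ and $\zeta$. Apply the logarithmic Sobolev inequality for $\pi$ to $x\mapsto u(x)\gamma_{A(x)}(\zeta)$, and integrate over $\zeta$. We obtain
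\[
{\rm Ent}_\pi(u)+\pi(u)J(y,z)\le\frac12\int\frac{|\nabla u|^2}u\,d\pi+\frac{\beta^2}2\int u\,\|\nabla_xA\|_*^2\,d\pi.
\]
Now integrate over $(y,z)$ with respect to $\mu\otimes\mu$. As $\pi(u)=p_{t+T}(y,z)$, we get
\[
I(t)-I(t+T)+\bE J\le-\tfrac12I'(t)+o(1).
\]
We have $ne^{-4t}\to0$ and $ne^{-2(t+T)}\to0$. So Lemma \ref{l-entropy}(1) gives $\bE J\le\log(1/\theta)+o(1)$.

Finally, let $\bar\gamma=\bE[\gamma_A\mid y,z]$. Then $J=-2\,\bE\big[\log\sqrt{\bar\gamma(\zeta)/\gamma_A(\zeta)}\mid y,z\big]$. Jensen's inequality, first given $\zeta$ and then over $\zeta$, yields
\[
e^{-J}\le\int\bE[\sqrt{\gamma_A}\mid y,z]^2\,d\zeta.
\]
Take expectations and use $A\approx\tau_{0,t+T}$.
\end{proof}

\subsection{Finitely valued frames}

For an unordered $k$-tuple $z$ in a Hermitian space $V$, set
\[
\Phi(z)=\Big(\sum_az_a^{\otimes j}\Big)_{1\le j\le k}\in\bigoplus_{j=1}^k\Sym^jV.
\]
On bounded sets, $\Phi$ and its inverse have moduli of continuity independent of $V$, because two tuples span a space of dimension at most $2k$.

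A section $\sigma$ is \emph{almost parallel} if $\tau_{0,t}\sigma(x_t)\approx\sigma(x_0)$ for each $t$. For bounded sections, this means that the spectral measure of $\sigma$ concentrates at $0$. The convergence is then uniform for bounded $t$. The condition holds if $\|\nabla\sigma\|_2\to0$. By the Poincar\'e inequality, a bounded almost parallel map to a fixed Hilbert space is close to a constant. Using $\Phi$, the same is true for tuples.

\begin{defn}
A \emph{$k$-frame} is an almost parallel measurable field $O$ of unordered $k$-tuples of unitary maps $T_x\to\bC^n$.
\end{defn}

\begin{prop}\label{p-frame}
Some subsequence admits a $k$-frame for a fixed $k\ge1$.
\end{prop}

\begin{proof}
The times $t$ with $n^{9/8}\le e^{2t}\le n^{5/4}$ form an interval whose length tends to infinity. By \eqref{e-dissipation} we may choose one such that $\bE|\nabla\bar\Gamma_t^\beta|^2\to0$ for all $\beta\in\bN$. By Lemma \ref{l-entropy}(1), we have $p_t\to1$ in $L^1(\mu\otimes\mu)$ and $\|\nabla\sqrt{p_t}\|_2\to0$. So for random $y$, the sections $\sqrt{p_t}\,\bar\Gamma_t^\beta(y,\cdot)$ and $\bar\Gamma_t^\beta(y,\cdot)$ are almost parallel.

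Let $\nu_{y,x}$ be the law of $\tau_{0,t}$ given $x_0=y$ and $x_t=x$. Let $D$ be the distance between two independent samples from it. We may assume that $D$ converges in law. By Proposition \ref{p-loop}, the limit has an atom of mass at least $\theta$ at $0$. Now let $\beta\to\infty$ so slowly that $\bar\Gamma_t^\beta$ remains almost parallel, and that both $\bP(D\le\beta^{-2})$ and $\bP(D\le\beta^{-1/2})$ converge to the mass of this atom.

For some $\delta\to0$ and most $(y,x)$, the conditional probability of $\beta^{-2}<D\le\beta^{-1/2}$ is at most $\delta^4$. Consider the points whose ball of radius $\beta^{-2}$ has mass at least $\delta$, and choose among them a maximal $\frac12\beta^{-1/2}$-separated set $A_1,A_2,\dots$. Let $m_1\ge m_2\ge\cdots$ be the masses of the balls of radius $2\beta^{-2}$ around these points.

The annulus around $A_a$ with radii $2\beta^{-2}$ and $\frac34\beta^{-1/2}$ has mass at most $\delta^3$. Every ball of radius $\frac18\beta^{-1/2}$ and mass at least $2\delta$ lies within distance $\frac34\beta^{-1/2}$ of some $A_a$. Hence, uniformly in $A$,
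\[
\langle\Gamma^\beta(A),\bar\Gamma_t^\beta(y,x)\rangle=\sum_am_a\exp\big(-\beta^2\|A-A_a\|_*^2/8\big)+o(1).
\]
So $\bar\Gamma_t^\beta$ determines, up to $o(1)$, the masses $m_a$ and the positions of those $A_a$ whose mass is bounded below.

In particular each $m_a$ is almost constant in $x$. Also $\bE m_1\ge\theta-o(1)$. We may therefore fix a point $y$ for which all the error terms tend to zero and the masses converge, with $\lim m_1>0$. Let $k$ be the number of masses with the largest limit, and identify $T_y$ with $\bC^n$. Then $\{A_1,\dots,A_k\}$ is a $k$-frame.
\end{proof}

From now on, $k$ is the smallest integer such that some subsequence has a $k$-frame $O=\{A_a\}$, and we restrict to that subsequence. Up to permutations, the Gram matrix of $O$ is almost constant, so we may assume that it converges. In the limit, the entries are at distance at least some $\delta_0>0$ from each other. Otherwise we could keep one entry from each cluster and decrease $k$.

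\begin{lem}\label{l-unique}
Let $O'$ be another $k$-frame. Up to $o(1)$, there are exactly $k$ matrices $U\in{\rm U}(n)$ with $O'\approx UO$. They are at mutual distance at least $\delta_0-o(1)$.
\end{lem}

\begin{proof}
The $k^2$-tuple $\{A'A^{-1}:A\in O,\ A'\in O'\}$ is close to a constant tuple. We may assume that the distances between its entries converge. Let $U$ be one of these entries. The $A\in O$ such that $UA$ is within $o(1)$ of an entry of $O'$ form a nonempty almost parallel tuple. By the minimality of $k$, it is all of $O$, so $O'\approx UO$. The possible $U$ are distinguished by the entry of $O'(x)$ to which they send $A_1(x)$, at one typical point $x$.
\end{proof}

\section{Covers and almost linear functions}\label{s-dichotomy}

In this section we prove the following dichotomy.

\begin{thm}\label{t-dichotomy}
For every $\theta>0$ and all sufficiently large $n$, an $n$-dimensional Ricci-flat cone $(X,\Delta)$ of density at least $\theta$ satisfies one of the following.
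\begin{enumerate}
\item There are at least $n/2$ linearly independent homogeneous functions on $X$ with degrees in $[1,1+n^{-4/5}]$.
\item There is a finite morphism of cones $X_1\to X$ of degree at least two that is \'etale outside a subset of codimension at least three.
\end{enumerate}
\end{thm}

Suppose there is a sequence of counterexamples, and let $O$ be a $k$-frame with $k$ minimal. We show that (1) holds if $k=1$, and that (2) holds if $k\ge2$.

\subsection{Single-valued frames}

Assume that $O=\{A\}$. Fix a good time $T\in[9,10]$. Let $\sigma$ be a field of contractions $T_x\to\bC^n$. Given $x_0$, apply the Poincar\'e inequality for $P_T(x_0,\cdot)$ to $\sigma(x_T)\bar\tau_T^*$. Using Lemma \ref{l-entropy}(3), we get, with normalized norms,
\[
\|\sigma\|_2^2-\|\vec P_T\sigma\|_2^2=\bE\,{\rm Var}\big(\sigma(x_T)\tau_{0,T}^*\mid x_0\big)\le2\|\nabla\sigma\|_2^2+C/n.
\]
Take $\sigma=\vec P_{2\log n}A$. If $m$ is the spectral measure of $A$, this reads
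\[
\int(1-e^{-2T\lambda}-2\lambda)\,n^{-4\lambda}\,dm(\lambda)\le C/n.
\]
The bracket is at least $\lambda$ on $[0,1/4]$. The integrand is at least $-C/n$ on $[1/4,\infty)$. Hence $\int_0^{1/40}\lambda\,dm\le Cn^{-9/10}$. Since $m$ concentrates at $0$, it follows that $m([0,n^{-4/5}])\to1$.

The rows of $A$ are $n$ orthogonal $(1,0)$-forms of equal norm. So the space $\mathcal E$ of $(1,0)$-forms with spectrum in $[0,n^{-4/5}]$ has dimension at least $n/2$.

Let $\alpha\in\mathcal E$ be a unit vector, and let $f=d^*\alpha$, the adjoint being taken in $L^2(\mu)$. By Proposition \ref{p-commute}, $f$ has spectrum in $[1,1+n^{-4/5}]$. The Weitzenb\"ock identity $\|f\|_2^2+\|d\alpha\|_2^2=1+\|\nabla\alpha\|_2^2$ shows that $\langle df,\alpha\rangle=\|f\|_2^2\to1$. Also $\|df\|_2\to1$. Thus $\|df-\alpha\|_2\to0$, and in particular $\|\bar\partial f\|_2\to0$. By \eqref{e-hormander}, $\Pi f\ne0$. So $\Pi d^*$ embeds $\mathcal E$ into the span of the homogeneous functions with degrees in $[1,1+n^{-4/5}]$. This proves (1).

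\subsection{An approximate map to the symmetric product}

Assume now that $k\ge2$. Fix a tuple $z^0$ of $k$ distinct points in $\bC^k$ whose Gram matrix is the limit of that of $O$.

For a Hermitian space $V$, let $\mathcal Z=\Phi(V^k)$. Power sums of degree at most $k$ generate the multisymmetric functions, so $\mathcal Z\cong V^k/\mathfrak S_k$. Let $\mathcal Z_0\subset\mathcal Z$ be the set of images of isometric copies of $z^0$. If $V$ is graded, we call a map from $X$ \emph{equivariant} when it intertwines the Reeb flow with the action $e^{iwg}$, $g\in\bR$, in weight $w$.

\begin{prop}\label{p-approx}
There are a graded Hermitian space $V$, with weights tending uniformly to $1$, and an equivariant regular map $F\colon X\to\bigoplus_{j\le k}\Sym^jV$ such that
\[
\|F\|_2\le C,\qquad\dist(F,\mathcal Z_0)\approx0,\qquad\|dF\|_\op\approx0.
\]
Moreover, no equivariant regular map $F^*\colon X\to\mathcal Z$ with $\|F^*-F\|_2\to0$ has a single-valued regular branch $X\to V$.
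\end{prop}

\begin{proof}
\emph{Step 1: coordinates.} For $s<t$, consider the tuple
\[
z_{s,t}=\big\{A\,\tau_{s,t}\,\br(x_t)/\sqrt{2n}\ :\ A\in O(x_s)\big\}\subset\bC^n.
\]
Let $T\to\infty$ slowly, so that $O$ is almost parallel over times up to $2T$. By Lemma \ref{l-entropy}(2), we may assume that $a(T)+a(2T)=o(n)$.

By \eqref{e-gauss}, $z_{-T,0}$ is, up to $o(1)$, the value of $O(x_{-T})$ on an independent isotropic Gaussian vector of mean square one. Hence its Gram matrix converges to that of $z^0$. Also, changing the frame by $o(1)$ in $\|\cdot\|_*$ changes the tuple by $o(1)$. In particular $z_{-2T,0}\approx z_{-T,0}$.

By the choice of $T$, there are bounded functions $\phi,\phi'$ with
\[
\phi(x_{-2T},x_0)\approx\Phi(z_{-2T,0})\approx\Phi(z_{-T,0})\approx\phi'(x_{-T},x_0).
\]
The Markov property gives $\phi'\approx P_T[\phi(\cdot,x_0)](x_{-T})$. By \eqref{e-lsi}, the variance of the last expression given $x_0$ is $O(e^{-2T})$. Therefore $z_{-T,0}\approx z(x_0)$ for a bounded tuple-valued function $z$ on $X$. By stationarity, $z(x_t)\approx z_{-T,t}$ for $t\in[0,1]$.

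\emph{Step 2: holomorphy.} The entries of $z_{-T,t}$ satisfy $dz_a=-z_a\,dt+n^{-1/2}A_a\,dB$. Since $\Phi_j$ is holomorphic and homogeneous, $e^{jt}\Phi_j(z_{-T,t})$ is a martingale. So $P_1\Phi_j(z)\approx e^{-j}\Phi_j(z)$. Thus $\Phi_j(z)$ is close in $L^2$ to a function $F_j$ with spectrum in $[j-o(1),j+o(1)]$.

Compare the It\^o representations of $F_j(x_1)$ and $\Phi_j(z_{-T,1})$ over $[0,1]$. The It\^o isometry shows that, in the Hilbert--Schmidt norm,
\begin{equation}\label{e-dF}
dF(x)\approx D\Phi(z(x))\circ\big(B_a/\sqrt{2n}\big)_a
\end{equation}
for some unitary maps $B_a\colon T_x\to\bC^n$, and that the error tends to zero in $L^2$. The right hand side is complex linear and has operator norm $O(n^{-1/2})$. By \eqref{e-hormander}, we may replace $F$ by $\Pi F$. Then $F_j$ is regular, with degrees $j+o(1)$. All our changes of $F$ have bounded spectrum, so a change of $o(1)$ in $L^2$ changes $dF$ by $o(1)$.

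\emph{Step 3: equivariance.} We use the averaging device of \cite{GH17}. For $g$ in the Reeb circle, $O_g(x)=O(gx)\,dg$ is a $k$-frame. It depends continuously on $g$ for convergence in measure. Lemma \ref{l-unique} holds uniformly in $g$, since it applies to every sequence of such elements.

Thus the pairs $(g,U)$ with $O_g\approx UO$, with $U$ taken up to $o(1)$, form a group which is a $k$-sheeted covering of the circle. Let $\mathbb T$ be its identity component. Choose measurable representatives $U_g$ for $g\in\mathbb T$. Uniformly in $g$ and $g'$, we have
\[
\|U_gU_{g'}-U_{gg'}\|_*\to0,\qquad z(gx)\approx U_g\,z(x).
\]

Parametrize $\mathbb T$ by the time $g\in\bR$ of the Reeb flow. By Step 2, $z(gx)\approx e^{ig}z(x)$ for bounded $g$. The entries of $z$ are isotropic Gaussian vectors up to $o(1)$. Hence $\|U_g-e^{ig}\|_*$ is either $o(1)$ or at least $\delta_0-o(1)$. By continuity from $g=0$, the first case occurs for all bounded $g$.

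Define an isometry $\iota\colon\bC^n\to L^2(\mathbb T,\bC^n)$ by $(\iota z)(g)=U_gz$, and let $\mathbb T$ act on the target by translations. Then $\iota z(gx)\approx g\cdot\iota z(x)$ uniformly in $g\in\mathbb T$. For bounded $g$, each entry satisfies $g\cdot\iota z_a\approx e^{ig}\iota z_a$. So $\iota z$ is close to the finite dimensional sum $V$ of the weight spaces with weights in a suitable interval $[1-o(1),1+o(1)]$.

Push $F$ forward by $\iota$ and by the projection to $V$, and average it over $\mathbb T$. The result is equivariant, and it differs from the push-forward by $\iota$ by $o(1)$. So it has the three stated properties.

\emph{Step 4: no branch.} Suppose that $z_1\colon X\to V$ is a regular branch of $F^*$. It is equivariant, so $\|\nabla dz_1\|_2\to0$ by \eqref{e-eigen}. The map $D\Phi$ is uniformly injective near the copies of $z^0$ (see Lemma \ref{l-geometry}). Hence \eqref{e-dF} shows that $\sqrt{2n}\,\iota^*dz_1$ is close to a unitary map in $\|\cdot\|_*$. This gives a $1$-frame, contrary to the minimality of $k$.
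\end{proof}

\subsection{An exact map}

We need some estimates on $\mathcal Z$ that do not depend on $\dim V$.

\begin{lem}\label{l-geometry}
There are $\delta,C>0$, depending only on $z^0$, such that the following hold for every $V$.
\begin{enumerate}
\item $\mathcal Z$ is the zero set of a polynomial map $\rho$ to a Hermitian space. The degree of $\rho$ and the norms of its homogeneous parts are at most $C$.
\item On the $3\delta$-neighborhood of $\mathcal Z_0$, the nearest point projection $\pi$ onto $\mathcal Z$ is smooth, and $C^{-1}|\rho(p)|\le|p-\pi(p)|\le C|\rho(p)|$.
\item A holomorphic map $F$ into this neighborhood satisfies
\[
|\bar\partial(\pi\circ F)|\le C\,|\rho(F)|\,\|dF\|_\op.
\]
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{Der04}, the ideal of $\mathcal Z$ is generated in weighted degrees at most $2\cdot k!$. The relations of these degrees form a polynomial functor of $V$. Evaluating them amounts to applying an orthogonal projection to a bounded number of tensor powers of $p$. This defines $\rho$ and proves (1).

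Write $V=\bC^k\oplus V'$, with $z^0\subset\bC^k$. Since the points of $z^0$ are distinct, $D\Phi(z^0)$ is injective, and its image is the kernel of $D\rho$. Both maps are natural in $V'$. Decomposing them into Schur functors of $V'$, we see that their nonzero singular values lie in a finite set independent of $V'$. The second derivatives of $\Phi$ and $\rho$ are uniformly bounded, and $\Phi^{-1}$ is uniformly continuous. So (2) follows from the implicit function theorem and unitary invariance.

For (3), write $\pi\circ F=\Phi(z)$ locally, and put $e=F-\Phi(z)$. Then $D\Phi(z)^*e=0$. Apply $\partial_{\bar i}$ and use that $F$ is holomorphic:
\[
D\Phi^*D\Phi\,(\partial_{\bar i}z)=\big(D^2\Phi(\partial_iz,\cdot)\big)^*e.
\]
The bilinear form $\langle D^2\Phi,e\rangle$ is obtained by contracting the tensors $e_j$ with $z_a^{\otimes(j-2)}$. So its \emph{Hilbert--Schmidt} norm is at most $C|e|$. Therefore $|\bar\partial z|\le C|e|\,\|\partial z\|_\op\le C|e|\,\|dF\|_\op$.
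\end{proof}

\begin{prop}\label{p-exact}
For $F$ as in Proposition \ref{p-approx}, there is an equivariant regular map $F^*\colon X\to\mathcal Z$ with $\|F^*-F\|_2\to0$.
\end{prop}

\begin{proof}
Fix a small $\eta>0$. By \eqref{e-hyper}, there is an $L^2$ ball of fixed radius around $F$ in which, for large $n$, every equivariant regular map $F_1$ satisfies
\[
\mu\big(\dist(F_1,\mathcal Z_0)>\delta\big)\le\eta,\qquad\big\|\,\|dF_1\|_\op\big\|_4\le\eta.
\]
Also $\|\rho(F)\|_2\to0$.

Let $\chi$ be a Lipschitz function of the distance to $\mathcal Z_0$, equal to $1$ up to $\delta$ and to $0$ beyond $2\delta$. For $F_1$ in the ball, put
\[
G=F_1-\chi(F_1)\big(F_1-\pi(F_1)\big),\qquad F_2=\Pi G.
\]
Both maps are equivariant. So $F_2$ is regular, with the same degrees as $F_1$. We have $\|F_2-F_1\|_2\le C\|\rho(F_1)\|_2$.

By Lemma \ref{l-geometry}, $|\bar\partial G|\le C|\rho(F_1)|\,\|dF_1\|_\op$. The estimates \eqref{e-hormander} and \eqref{e-hyper} then give
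\[
\|F_2-G\|_2\le C\eta\|\rho(F_1)\|_4\le C\eta\|\rho(F_1)\|_2.
\]
Suppose that $F_2$ is also in the ball. Let $\Omega$ be the set where $F_1$ and $F_2$ are both within $\delta$ of $\mathcal Z_0$. On $\Omega$ we have $\rho(G)=0$, so $|\rho(F_2)|\le C|F_2-G|$. The complement has measure at most $2\eta$. By \eqref{e-hyper} again, it carries at most half of the $L^2$ norm of $\rho(F_2)$. For $\eta$ small, we conclude that
\[
\|\rho(F_2)\|_2\le C\eta\|\rho(F_1)\|_2\le\tfrac12\|\rho(F_1)\|_2.
\]
Starting from $F$, the iteration therefore stays in the ball. It converges to a map $F^*$ with $\rho(F^*)=0$ and $\|F^*-F\|_2\le C\|\rho(F)\|_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-dichotomy}]
Only the case $k\ge2$ remains. Consider the discriminant of $F^*$,
\[
f=\prod_{a\ne b}(z_a-z_b)\in\Sym^{k(k-1)}V.
\]
It is a universal polynomial in the $F_j^*$, computed in the symmetric algebra. So $|f|$ is close to a positive constant, and $\|df\|_\op\approx0$. By Lemma \ref{l-negative}(2), the set $\{f=0\}$ has codimension at least three.

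Outside this set, the entries of $F^*$ define an \'etale cover of degree $k$. It has no section, since a section would extend to a regular branch on $X$. Normalize $X$ in one of its connected components. The result is a cone by equivariance, and it satisfies (2).
\end{proof}

\section{Hyperplane sections}\label{s-section}

In this section we use almost linear functions to lower the dimension. It is essential that the loss in density is summable over $n$.

\begin{thm}\label{t-cut}
Let $X$ be a K-semistable cone without boundary, of sufficiently large dimension $n$. Assume that an $\eta$-model of $X$, with $\eta\le n^{-3}$, satisfies Theorem \ref{t-dichotomy}(1). Then there is a klt singularity $Y'$ of dimension $n-1$ such that
\[
\theta(Y')\ge(1-n^{-4/3})\,\theta(X),
\]
and such that property $P(e)$ for $Y'$ implies property $P(e)$ for $X$.
\end{thm}

\subsection{Almost Ricci-flat cones}

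The first inequality below is a version for cones of the one in \cite{DS20}. The second says that the loss in volume is quadratic, up to a logarithm, even when the Ricci potential is only small in $L^1$.

\begin{lem}\label{l-ding}
Let $(Y,\Delta;\xi)$ be a cone with $\xi$ rational. Let $\phi$ be a bounded psh metric on $\mathcal L=-(K_S+\Delta_S)$. Let $\nu_\MA$ and $\nu_\can$ be the probability measures proportional to $\MA(\phi)$ and $e^{-\phi}$, and assume that $\nu_\can=g\,\nu_\MA$. Put $\Theta=\hvol(Y,\Delta)/\hvol_{Y,\Delta}(\xi)$.
\begin{enumerate}
\item $\log\Theta\ge-\int\log g\,d\nu_\can$.
\item If $\int\min(|\log g|,n)\,d\nu_\can\le n^{-0.71}$ and $n$ is large, then $\log\Theta\ge-n^{-1.4}$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{LX20}, it suffices to test the invariant valuations $v=a\xi+v'$, where $v'$ is a divisorial valuation on $S$. Write $A'=A_{S,\Delta_S}(v')$, and scale $v$ so that $A(v)=an+A'=n$. Let $\vartheta$ be a random variable with $\bP(\vartheta\ge\lambda)=\vol(\mathcal L;v'\ge\lambda)/\vol(\mathcal L)$. The volume formula of \cite{LL19} gives
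\begin{equation}\label{e-volume}
\frac{\hvol(v)}{\hvol(\xi)}=\bE\Big(1+\frac{\vartheta-A'}n\Big)^{-n}\ge\bE\,e^{A'-\vartheta}.
\end{equation}

Following \cite{RWN14}, let $\phi_\lambda$ be the envelope of the psh metrics $\psi\le\phi$ with $v'(\psi)\ge\lambda$. Put
\[
\phi^t={\sup_{\lambda\ge0}}^*(\phi_\lambda+t\lambda),\qquad\dot\phi=\sup\{\lambda:\phi_\lambda=\phi\}\ge0.
\]
By \cite[Theorem 3.8]{DDL18}, we have $\MA(\phi_\lambda)\le1_{\{\phi_\lambda=\phi\}}\MA(\phi)$. Hence
\begin{equation}\label{e-dominate}
\nu_\MA(\dot\phi\ge\lambda)\ge\bP(\vartheta\ge\lambda).
\end{equation}

The function $t\mapsto-\log\int e^{-\phi^t}$ is convex \cite[Appendix C]{BBEGZ}. Its slope at infinity is at most $A'$. To see this, rescale so that $v'=\ord_E$. Near a general point of $E=\{s=0\}$, the weight $\phi^t$ is bounded above on $\{|s|^2\le e^{-t}\}$, and this set has measure at least $ce^{-tA'}$. Since $\phi^t\ge\phi+t\dot\phi$, we obtain
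\begin{equation}\label{e-slope}
\int\dot\phi\,d\nu_\can\le A'.
\end{equation}
By \eqref{e-dominate}, the right side of \eqref{e-volume} is at least $\int e^{A'-\dot\phi}g^{-1}d\nu_\can$. Jensen's inequality and \eqref{e-slope} prove (1).

For (2), recall that $\vartheta$ is distributed as a coordinate on an Okounkov body of dimension $n-1$. Let $m$ be its mean and $s$ its standard deviation. By log-concavity (see \cite{KLS95}), we have $m\le ns$, and
\[
\bP(|\vartheta-m|>ts)\le Ce^{-ct},\qquad\log\bE\,e^{m-\vartheta}\ge c\min(s^2,s).
\]
Let $\kappa=n^{-0.71}$, $W=(\dot\phi-m)/s$ and $t=C'\log n$, where $C'$ is large. The total variation distance between $\nu_\can$ and $\nu_\MA$ is at most $\kappa$. By \eqref{e-dominate}, the truncation of $W$ to $[-t,t]$ therefore has $\nu_\can$-mean at least $-2t\kappa-1/n$.

On the set $\{W<-t\}$ we have $|W|\le n$. The part of this set where $\log g\ge c|W|/2$ contributes at most $C\kappa$ to $\int|W|\,d\nu_\can$. The rest contributes at most $\int_{W<-t}|W|e^{c|W|/2}d\nu_\MA\le1/n$. So \eqref{e-slope} gives $A'-m\ge-Cs\kappa\log n$. The logarithm of \eqref{e-volume} is then at least
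\[
c\min(s^2,s)-Cs\kappa\log n\ge-C\kappa^2\log^2n\ge-n^{-1.4}.\qedhere
\]
\end{proof}

\begin{lem}\label{l-subharmonic}
On a Ricci-flat cone with $n\ge2$, let $\psi$ be a subharmonic function on $M$. Assume that for some $a\ge0$, the function $\psi_0=\psi-a\log r^2$ is invariant under scaling and bounded above. Then
\[
\int\psi_0\,d\mu\ge\sup\psi_0-Ca\log n.
\]
\end{lem}

\begin{proof}
Assume that $\sup\psi_0=0$. Two points of $B=M\cap\{r\le2\sqrt n\}$ can be joined in $M$ by a path of length at most $5\sqrt n$ that passes near the vertex. By \eqref{e-lsi}, for $t=C\log n$ their transition probabilities at time $t/2$ are within $1/2$ in total variation. The Cauchy--Schwarz inequality gives $p_t\ge1/4$ on $B\times B$.

Let $r(x)^2=2n$. Then $P_tr^2(x)=2n$, so $P_t\log r^2(x)\le\log r(x)^2$. Since $L\psi\ge-2a$ and $\mu(B)\ge1/2$, we get
\[
\psi_0(x)-2at\le P_t\psi_0(x)\le\frac18\int\psi_0\,d\mu.
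\]
Now take the supremum over $x$.
\end{proof}

\subsection{Equalizing the degrees}

To prove Theorem \ref{t-cut}, we consider a sequence of cones satisfying its hypothesis, with $n\to\infty$. The almost linear functions may have distinct degrees, so that no homogeneous one is general. We first remedy this by a degeneration. Fix rational numbers $\epsilon\in[\frac12n^{-3/4},n^{-3/4}]$.

\begin{prop}\label{p-equal}
There is a divisorial valuation on $X$ whose graded ring defines a Ricci-flat cone $(Y,\Delta_Y;\xi)$ with the following properties.
\begin{enumerate}
\item $\xi(\Delta_Y)\le2\epsilon$, and $\hvol_Y(\xi)\ge(1-n^{-2})\hvol(X)$.
\item For some $w\le1+\epsilon$, the dimension of the space of functions of degree $w$ on $Y$ tends to infinity.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(X,\Delta_0)$ be the given model, and put $\mathsf V=\hvol(X,\Delta_0)$. Choose orthonormal homogeneous functions $f_1,\dots,f_m$ of degrees $w_i\in[1,1+n^{-4/5}]$, where $m\to\infty$ slowly. Let $\fa$ be the ideal that they generate.

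First consider $\Delta_2=\Delta_0+\frac{2\epsilon}m\sum\dv(f_i)$, with the unchanged metric. In the notation of Lemma \ref{l-ding}, $g$ is proportional to $e^{-2\epsilon u}$, where
\[
u=\frac1m\sum_i\log\frac{|f_i|^2}{(r^2/2n)^{w_i}}.
\]
By Lemmas \ref{l-gaussian} and \ref{l-negative}(1), $u$ is close to a constant and has uniformly exponential tails. So $(X,\Delta_2)$ is klt, and $\int\log g\,d\nu_\can=o(\epsilon^2)$. As $w_i-1=o(\epsilon)$, Lemma \ref{l-ding}(1) gives
\begin{equation}\label{e-delta2}
\log\hvol(X,\Delta_2)\ge\log\mathsf V-2\epsilon-o(\epsilon^2).
\end{equation}

Next let $\ell_1,\dots,\ell_K$ be general linear combinations of the $f_i$, with $K=n^5$. Put $\Delta_1=\Delta_0+\frac\epsilon K\sum\dv(\ell_i)$. By Lemma \ref{l-negative}(1) and semicontinuity, $\lct(X,\Delta_0;\ell_i)\ge c$. So $(X,\Delta_1)$ is klt at the vertex. Testing the Reeb vector gives
\begin{equation}\label{e-delta1}
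\log\hvol(X,\Delta_1)\le\log\mathsf V-\epsilon.
\end{equation}

Let $v$ be the minimizer for $(X,\Delta_1)$, with $A_{X,\Delta_1}(v)=n$, and let $w=v(\fa)$. We have $v(\ell_i)\le Cn$ for all $i$, and $v(\ell_i)=w$ for all but at most $m$ indices. Thus $v(\Delta_1-\Delta_0)=\epsilon w+o(\epsilon^2)$, and
\[
A_{X,\Delta_2}(v)\le n-\epsilon w+o(\epsilon^2).
\]
Testing $v$ on $(X,\Delta_2)$ and using \eqref{e-delta2} and \eqref{e-delta1}, we find $\epsilon+\epsilon w\le2\epsilon+o(\epsilon^2)$. That is,
\begin{equation}\label{e-wupper}
w\le1+o(\epsilon).
\end{equation}

Let $(Y,\Delta';\xi_v)$ be the stable degeneration of $(X,\Delta_1)$. Let $\fb$ be the ideal generated by the initial forms of the $\ell_i$ with $v(\ell_i)=w$, and let $h$ be its height. We have $\lct(Y;\fb)\le h$. So there is an invariant valuation $u$ with $A_Y(u)\le h\,u(\fb)$, and hence
\[
A_{Y,\Delta'}(u)\le(h-\epsilon/2)\,u(\fb).
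\]
On the other hand, $Y$ is Cohen--Macaulay. Its coordinate ring is therefore free over the polynomial ring on $h$ general elements of $\fb$ of degree $w$. Using the resulting monomial basis, we get $S(\xi_v;u)\ge h\,u(\fb)/w$. Apply Theorem \ref{t-known}(3) to $u+a\xi_v$ and let $a\to0$. This gives $w\ge1+\epsilon/2h$. By \eqref{e-wupper}, $h\to\infty$.

The generators of $\fb$ have the same weight for the torus generated by $\xi_v$. We also have
\[
\xi_v(\Delta')=(1+o(1))\epsilon,\qquad\hvol_Y(\xi_v)=\hvol_X(v)\ge\hvol(X).
\]
So a sufficiently close model of $(Y,\Delta';\xi_v)$, as in Lemma \ref{l-model}, has the required properties.
\end{proof}

\subsection{A general section}

\begin{proof}[Proof of Theorem \ref{t-cut}]
Let $(Y,\Delta_Y;\xi)$ be as in Proposition \ref{p-equal}. Choose orthonormal functions $f_1,\dots,f_m$ of degree $w$, where $m\to\infty$ slowly and $m\le\log n$. By \eqref{e-eigen}, $w\ge1$. By Lemmas \ref{l-gaussian} and \ref{l-negative}, every negative moment of $f=m^{-1/2}(f_1,\dots,f_m)$ is bounded.

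In particular, the ideal of $f$ has log canonical threshold greater than one. By Bertini's theorem on a log resolution and adjunction, $Y'=\{\ell=0\}$ is klt for a general $\ell=\sum a_if_i$. The filtration by degree plus $\ell$-adic order degenerates $Y$ to $Y'\times\bC$. Applying Lemma \ref{l-lift} twice, we see that property $P(e)$ passes from $Y'$ to $X$.

Let $\tilde w=nw/A_Y(\xi)=1+O(\epsilon)$. By adjunction,
\begin{equation}\label{e-adjunction}
\frac{\hvol_{Y'}(\xi)}{(n-1)^{n-1}}=\tilde w\Big(\frac{n-\tilde w}{n-1}\Big)^{n-1}\frac{\hvol_Y(\xi)}{n^n}\ge(1-C\epsilon^2)\,\theta(X).
\end{equation}
It remains to choose $\ell$ so that the induced metric on $Y'$ satisfies Lemma \ref{l-ding}(2).

Let $Q$ be the multiple of the matrix $r^{2-2w}\langle df_i,df_j\rangle$ with $\int Q\,d\mu={\rm id}$. We write $Q(\ell)$ for its value on the unit vector $(a_i)$. It is bounded, by \eqref{e-lsi}. On a Ricci-flat manifold, the logarithm of the norm of a holomorphic form is subharmonic. So Lemma \ref{l-subharmonic}, applied to $d\ell$, and Jensen's inequality give
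\[
Q\le1+C\epsilon\log n\quad\text{everywhere}.
\]
At a point where $\tr\,Q\ge m$, it follows that $\log\det Q\ge-Cm^2\epsilon\log n$. By the same lemma for $df_1\wedge\dots\wedge df_m$, this bound also holds for $\int\log\det Q\,d\mu$.

Write $\Delta_Y=\sum c_i\dv(g_i)$. Let $b$ be the scale invariant part of $\sum c_i\log|g_i|^2$, normalized by $\sup b=0$. The lemma applies to $b$ as well. Altogether, the function $W=|b|+\max_\ell|\log Q(\ell)|$ satisfies
\[
\int W\,d\mu\le n^{-0.745}.
\]

Let $\mu_\ell=\delta(\ell)\mu$ be the residue of $\mu$ on $\{\ell=0\}$. The average of $\mu_\ell$ over the unit vectors $(a_i)$ is proportional to $|f|^{-2}\mu$, and $\int|f|^{-2}d\mu\ge1$. Splitting the integral at $|f|=n^{-0.01}$, we find
\[
\int\min(W,n)\,|f|^{-2}d\mu\le n^{-0.725}+\frac1n\int|f|^{-202}d\mu<n^{-0.72}.
\]
So there is a general $\ell$ for which the mean of $\min(W,n)$ with respect to $\mu_\ell$ is at most $n^{-0.72}$.

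On the base of $Y'$, taken without the boundary $\Delta_Y$, the measures $\nu_\MA$ and $\nu_\can$ are proportional to the images of $Q(\ell)\mu_\ell$ and $e^b\mu_\ell$. Both $Q(\ell)$ and $e^b$ are bounded above, and both have mean $1+O(n^{-0.72})$. Hence
\[
\int\min(|\log g|,n)\,d\nu_\can\le Cn^{-0.72}.
\]
Lemma \ref{l-ding}(2) and \eqref{e-adjunction} now give $\theta(Y')\ge(1-n^{-4/3})\theta(X)$.
\end{proof}

\section{Applications}

We can now deduce the statements of the introduction.

\begin{proof}[Proof of Theorem \ref{t-main}]
Choose $n_0$ such that Theorem \ref{t-dichotomy} for $\theta/4$ and Theorem \ref{t-cut} hold in all dimensions $n>n_0$, and such that $\prod_{j>n_0}(1-j^{-4/3})\ge1/2$. By Theorem \ref{t-known}(4), there is an $e$ that bounds the multiplicity of all klt singularities of dimension at most $n_0$ and density at least $\theta/2$. For $n\ge n_0$, put
\[
\theta_n=\theta\prod_{j>n}(1-j^{-4/3})\in[\theta/2,\theta].
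\]
We claim that every $n$-dimensional klt singularity of density at least $\theta_n$ has property $P(e)$.

This is clear for $n=n_0$. Let $n>n_0$ be the smallest dimension in which it fails. Since densities are at most $1$, we may choose a counterexample $X$ whose density is more than half the supremum of the densities of the counterexamples of dimension $n$. By Theorem \ref{t-known}(2) and Lemma \ref{l-lift}, we may assume that $X$ is a K-semistable cone. Apply Theorem \ref{t-dichotomy} to an $\eta$-model of $X$ with $\eta\le n^{-3}$.

In case (1), Theorem \ref{t-cut} gives a singularity $Y'$ of dimension $n-1$ and density at least $\theta_{n-1}$. So $Y'$ has property $P(e)$, and hence so does $X$. In case (2), the cover $X_1$ is klt and $\theta(X_1)\ge2\theta(X)$, by Theorem \ref{t-known}(1). So $X_1$ has property $P(e)$, and again so does $X$. This proves the claim.

Now let $\theta(x,X)\ge\theta$, and let $S$ be the extension given by property $P(e)$. The smooth loci of the henselization and of the completion have the same finite \'etale covers, by Popescu's theorem and smooth base change. So the completed local ring of $\tX$ is a finite extension of $S$, of degree at most $1/\theta$. It follows that $\mult_{\tilde x}\tX\le e/\theta$. Since $\tX$ is Cohen--Macaulay, its embedding codimension is less than its multiplicity, by Abhyankar's inequality. We may take $C(\theta)=e/\theta$.
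\end{proof}

\begin{proof}[Proof of Theorem \ref{t-ci}]
Write the completed local ring of $\tX$ as $P/I$, with $P$ regular of minimal dimension, and let $c$ be the height of $I$. Dividing by $n$ general linear forms does not change the Betti numbers. It gives an Artinian ring of length at most $C(\theta)$ in $c\le C(\theta)$ variables. So a minimal presentation $P^{b_2}\to P^{b_1}\to I$ has $b_1$ and $b_2$ bounded in terms of $\theta$.

Suppose that $b_1>c$. The locus where $\tX$ is not a local complete intersection is cut out by the minors of size $b_1-c$ of this presentation. It contains $\tilde x$. By Krull's height theorem, its codimension is at most some $N(\theta)$. But $\tX$ is smooth over the smooth locus of $X$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-sasaki}]
The cone over the universal cover $\widetilde\Sigma$ is a K-semistable cone that is smooth away from its vertex. Its density is ${\rm Vol}(\widetilde\Sigma)/{\rm Vol}(S^{2n-1})\ge\theta$ (see \cite{LL19, LX18}). By Theorem \ref{t-ci}, it is a complete intersection. Minimal generators and relations can be chosen homogeneous. The link of an $n$-dimensional isolated complete intersection singularity is $(n-2)$-connected \cite{Ham71}.
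\end{proof}

\end{document}
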